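# Low-degree points on $X_0(p)$ and uniform bounds for isogenies in odd degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d$. We prove that for every sufficiently large prime $p\not\equiv1\pmod{24}$, each noncuspidal point of degree at most $d$ on $X_0(p)$ is Galois conjugate to its Atkin–Lehner image. The same holds for a set of primes of density one. For these primes, no elliptic curve over any number field of odd degree at most $d$ has a rational $p$-isogeny. The results are unconditional.

## 1. Introduction

Barrios and Roy [BR] classify the additive reduction of elliptic curves over $\mathbb Q$ with a torsion point. Classifications of this kind can be complete because Mazur's theorems [Ma1, Ma2] leave only finitely many torsion and isogeny families over $\mathbb Q$. Over number fields of degree $d$, the finiteness for torsion is Merel's theorem [Me1]. The finiteness for isogenies is open for every $d>1$:

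> Is there a bound, depending only on $d$, for the primes $p$ such that a non-CM elliptic curve over a number field of degree $d$ has a rational $p$-isogeny?

### Previous results

* For a *fixed* field $K$ containing no Hilbert class field of an imaginary quadratic field, Momose [Mo] and Larson–Vaintrob [LV] bound $p$ under GRH. Momose does so unconditionally for quadratic $K$.
* Banwait and Derickx [BD] give bounds uniform in $d$ under a condition on the signature of the isogeny, whose trace lies in $[0,12d]$. They treat traces not divisible by $6$, the traces $0$ and $12d$, and, under GRH, traces congruent to $6$ modulo $12$. The other multiples of $12$ remain open even under GRH.
* Assuming Brumer's conjecture, Parent [Pa2] bounds the height of quadratic points of $X_0(p)$ that do not come from $X_0^+(p)(\mathbb Q)$.
* Over $\mathbb Q$, Bilu and Parent [BP] exclude normalizers of split Cartan subgroups for large $p$.

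### New results

Let $w$ be the Atkin–Lehner involution of $X_0(p)$.

**Theorem 1.** *Let $d\ge1$ and $m\neq0$ be integers. There is a computable constant $C(d,m)$ with the following property. Let $p>C(d,m)$ be a prime with $\left(\frac mp\right)=-1$, and let $x\in X_0(p)(\overline{\mathbb Q})$ be a noncuspidal point of degree at most $d$. Then $w(x)$ is a Galois conjugate of $x$, different from $x$.*

Every prime $p>3$ with $p\not\equiv1\pmod{24}$ has one of $-1,2,3$ as a nonresidue. Using more values of $m$ covers a set of primes of density one.

**Corollary 2.** *Fix $d$. For all but finitely many primes $p\not\equiv 1\pmod{24}$, and for a set of primes of density one, no elliptic curve over any number field of odd degree at most $d$ has a rational $p$-isogeny.*

To my knowledge, this was not known for any infinite set of primes, even for cubic fields and even under GRH. For $d=2$, Theorem 1 says that every noncuspidal quadratic point comes from $X_0^+(p)(\mathbb Q)$. The next consequence holds in all degrees.

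**Corollary 3.** *Let $p>C(2d,m)$ and $\left(\frac mp\right)=-1$. No non-CM elliptic curve over a number field of degree at most $d$ has a rational cyclic $p^2$-isogeny, or has mod $p$ Galois image inside the normalizer of a split Cartan subgroup.*

For a fixed field, the restriction on $p$ disappears.

**Corollary 4.** *Let $K$ be a number field of odd degree or, more generally, one in which no subfield has an automorphism of order $2$. Only finitely many primes are degrees of $K$-rational isogenies of elliptic curves.*

Zero-free half-planes for Dedekind zeta functions were announced in 2026 (see [QRH]). They should give another route to Corollary 4. We do not use them.

Theorem 1 falls short of the full question in two ways. It allows an infinite sequence of exceptional primes whose least quadratic nonresidue tends to infinity. It also says nothing about isogenies between Galois conjugate curves. The constant is computable in principle, but we do not make it explicit.

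### Method

As in the work of Mazur, Kamienny and Merel, the point $x$ gives a divisor of bounded degree that vanishes in the winding quotient. We cannot assume that $x$ reduces to a cusp anywhere. Following [Me2, Pa1], we work at $p$, where supersingular reductions of CM points give characters of the torus of the winding quotient.

The new step is to turn the divisor into a rational function of bounded degree on the $j$-line modulo $p$, whose norms or traces over CM points are essentially trivial. Letting $p\to\infty$ produces such a function in characteristic zero. Theorem 9 below shows that none exists.

The proof of Theorem 9 compares global heights with local intersection numbers, in the spirit of Habegger [Ha] and Charles [Ch]. A related support problem is studied in [CD].

## 2. Singular moduli

For a negative discriminant $\Delta$, let $\mathcal C_\Delta$ be the set of roots of the Hilbert class polynomial $H_\Delta\in\mathbb Z[j]$, and let $h(\Delta)=\#\mathcal C_\Delta$. Write $\operatorname{ht}$ for the absolute logarithmic height and $\Phi_N$ for the modular polynomial. For an absolute value $|\cdot|_v$ on $\overline{\mathbb Q}$ extending a standard one on $\mathbb Q$, put
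$$\delta_v(x,y)=\log^+\frac1{|x-y|_v}.$$

We use the following known results.

**(S1)** (Deuring lifting; [GZ, §2], [Gr1].) Let $\bar E/\overline{\mathbb F}_\ell$ be an elliptic curve. Let $\mathcal O\subset\operatorname{End}\bar E$ be an optimally embedded quadratic order of discriminant $\Delta$ and conductor prime to $\ell$. Then $(\bar E,\mathcal O)$ lifts to a curve with $j$-invariant in $\mathcal C_\Delta$. The lift is unique if $\ell\nmid\Delta$, and there are at most two lifts otherwise.

**(S2)** [GZ, Prop. 2.3]. Let $E,E'$ be elliptic curves over a complete discrete valuation ring of mixed characteristic, with uniformizer $\varpi$ and algebraically closed residue field. Then
$$\operatorname{ord}_\varpi(j(E)-j(E'))=\sum_{i\ge1}\tfrac12\#\operatorname{Isom}(E\bmod\varpi^i,E'\bmod\varpi^i).$$
Each term is at most $12$.

**(S3)** (Colmez, Nakkajima–Taguchi; see [BHK, §4].) For $y\in\mathcal C_\Delta$, we have $\operatorname{ht}(y)+1\gg\log|\Delta|$.

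**(S4)** [Co]. The logarithmic height of $\Phi_N$ is $O(\psi(N)\log 2N)$, where $\psi(N)$ is its degree in each variable.

**(S5)** (See [GS].) The upper density of fundamental $\Delta<0$ with $h(\Delta)<\varepsilon\sqrt{|\Delta|}$ tends to $0$ with $\varepsilon$.

The next lemma is a form of an observation of Gross and Zagier.

**Lemma 5.** *Let $E$ be an elliptic curve over an Artin local ring of characteristic $\ell^k$. Let $\alpha,\beta$ be noncommuting endomorphisms of discriminants $\Delta,\Delta'$. Put $a=2\alpha-\operatorname{tr}\alpha$ and $b=2\beta-\operatorname{tr}\beta$, and write $ab+ba=2t$. Then $\pi=\alpha\beta-\beta\alpha$ has degree $(\Delta\Delta'-t^2)/4$, and this is a positive multiple of $\ell^k$.*

*Proof.* We have $\pi=(ab-t)/2$, so $\pi^2=-(\Delta\Delta'-t^2)/4$. Endomorphisms act on the Lie algebra through a commutative ring. Hence $\pi$ acts as zero, and so does the integer $\pi^2$. ∎

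**Lemma 6.** *Let $x\in\overline{\mathbb Q}$. Let $\mathcal Y$ be the set of singular moduli with fundamental discriminant of absolute value at most $X$. Let $\sum'$ denote the sum over $\mathcal Y$ with the two points $v$-adically closest to $x$ omitted.*

1. *If $v\mid\ell$, then $\sum'\delta_v(x,y)\ll(X\ell^{-1/2}+X^{3/2}\ell^{-1})\log\ell$, with an absolute constant. If $x$ is ordinary at $v$, the sum is zero.*
2. *If $v$ is archimedean, then $\sum'\delta_v(x,y)\ll_{x,v}X^{3/2}$.*

*Proof.* (1) We may assume that $x$ is $v$-integral. The ordinary case follows from (S1), so assume that $x$ is supersingular. Work over a ring as in (S2) over which all the curves involved have good reduction and all their endomorphisms are defined. Let $j(E)=x$.

Fix $k\ge1$ and put $I=(\ell^{k-1}\varpi)$. If $\delta_v(x,y)>12(k-1)\log\ell$, then by (S2) the curve with invariant $y$ is isomorphic to $E$ modulo $I$. So $y$ gives a primitive vector of degree at most $X$ in the lattice
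$$L=\{2\alpha-\operatorname{tr}\alpha:\alpha\in\operatorname{End}(E\bmod I)\}.$$
By (S1), each line in $L$ arises from at most two $y$.

Let $\mu_1\le\mu_2\le\mu_3$ be the successive minima of $L$ for the norm $\sqrt{\deg}$, with any missing minima set to $\infty$. Lemma 5 gives $\mu_1\mu_2\ge\ell^{k/2}$, hence $\mu_1\mu_2\mu_3\ge\ell^{3k/4}$. Also $L$ lies in the corresponding lattice of the special fibre, which has covolume $2\ell$. Hence $\mu_1\mu_2\mu_3\ge\ell$.

If $\sqrt X<\mu_2$, all our vectors lie on one line. Otherwise their number is $O(X/(\mu_1\mu_2)+X^{3/2}/(\mu_1\mu_2\mu_3))$. The number of $y$ in question is therefore at most
$$2+O\bigl(X\ell^{-k/2}+X^{3/2}\ell^{-\max(1,3k/4)}\bigr).$$
Summing over $k$ proves (1).

(2) Write $x=j(\tau_0)$. If $\delta_v(x,y)>t\ge0$, then $y=j(\tau)$ with $\tau$ in a fixed compact set and $|\tau-\tau_0|\ll\varepsilon:=e^{-t/3}$. The primitive form $(a,b,c)$ with root $\tau$ has $a\ll\sqrt X$. The ratios $b/a$ and $c/a$ lie in fixed intervals of length $O(\varepsilon)$.

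There are $O(\sqrt X(1+\varepsilon\sqrt X)^2)$ such forms, and at most one when $\varepsilon X$ is sufficiently small. Integrating over $t$ proves (2). ∎

**Lemma 7.** *Let $x\in\overline{\mathbb Q}$ be a non-CM $j$-invariant. The primes $\ell$ such that $x$ is supersingular at some place above $\ell$ have density zero.*

*Proof.* Let $F=\mathbb Q(x)$, choose $E/F$ with invariant $x$, and let $\rho:G_F\to\mathrm{PGL}_2(\mathbb Q_2)$ be its projective $2$-adic representation. Its image is open [Se].

Let $g\in G_{\mathbb Q}$ be a Frobenius element at a supersingular place above a large $\ell$. Supersingular invariants lie in $\mathbb F_{\ell^2}$, and the twelfth power of a supersingular Frobenius endomorphism is an integer. Hence
$$g^2\in G_F,\qquad \rho(g^2)^{12}=1.$$
These conditions define a closed subset of $G_{\mathbb Q}$ with finitely many conjugates. By Chebotarev's theorem, it suffices to show that this subset has measure zero.

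Fix $g$ with $g^2\in G_F$, and let $u$ range over a small open normal subgroup of $G_{\mathbb Q}$. Then
$$\rho((gu)^2)=\rho(g^2)\,\rho(g^{-1}ug)\,\rho(u).$$
If $E$ and its $g$-conjugate are not geometrically isogenous, then $u\mapsto(\rho(g^{-1}ug),\rho(u))$ has open image, by the theorems of Serre and Faltings. The condition then holds on a null set of $u$.

If they are isogenous, then $g$ lies in the stabilizer of the isogeny class of $E$. The representation $\rho$ extends to this stabilizer, because isogenies between non-CM curves are unique up to scalars. The condition becomes $\rho(gu)^{24}=1$, which again defines a null set. ∎

**Lemma 8.** *Let $x_1,\dots,x_s\in\overline{\mathbb Q}$ be distinct, pairwise isogenous, non-CM $j$-invariants. After renumbering them, there is an irreducible curve $Y\subset\mathbb A^s_{\overline{\mathbb Q}}$ through $(x_1,\dots,x_s)$ such that:*

1. *for fixed integers $N_i$, we have $\Phi_{N_i}(y_1,y_i)=0$ on $Y$;*
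2. *for each fundamental $\Delta$ and each $y_1\in\mathcal C_\Delta$, there is a point $(y_1,\dots,y_s)\in Y$ with $y_i\notin\mathcal C_\Delta$ for all $i\ge2$.*

*Proof.* Write $x_i=j(\Lambda_i)$ with commensurable lattices $\Lambda_i\subset\mathbb C$. Let $Y$ be the modular curve traced out by $(j(\phi\Lambda_i))_i$, where $\phi$ runs over the orientation-preserving real linear automorphisms of $\mathbb C$. It satisfies (1).

For each prime $q$, the lattices give vertices in the Bruhat–Tits tree at $q$. These vertices coincide for almost all $q$. Go through the other primes in turn. At each one, choose a leaf of the subtree spanned by the lattices still retained, and keep only the lattices at that leaf. If the subtree is a single vertex, do nothing. One lattice survives; call it $\Lambda_1$.

Each prime $q$ at which lattices were discarded determines a sublattice $\Lambda^{(q)}\subset\Lambda_1$ of index $q$. Its vertex lies on the path from $\Lambda_1$ to every lattice discarded at $q$.

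Write $y_1=j(\mathfrak a)$ for an ideal $\mathfrak a$ of the order $\mathcal O_\Delta$. At most two of the $q+1$ sublattices of index $q$ in $\mathfrak a$ are ideals. Since $\mathrm{SL}_2(\mathbb Z)\to\prod_q\mathrm{SL}_2(\mathbb F_q)$ is onto, we can choose $\phi$ so that $\phi\Lambda_1=\mathfrak a$ and no $\phi\Lambda^{(q)}$ is an ideal. The $\mathcal O_\Delta$-stable vertices form a subtree. So no $\phi\Lambda_i$ with $i\ge2$ is $\mathcal O_\Delta$-stable. ∎

## 3. Norms and traces over CM points

For a rational function $R(j)$, put
$$\mathrm N_\Delta(R)=\prod_{H_\Delta(y)=0}R(y),\qquad \mathrm{Tr}_\Delta(R)=\sum_{H_\Delta(y)=0}R(y).$$
Roots are counted with multiplicity, so these make sense in any characteristic. For a homomorphism $\chi:\mathbb Q^\times\to\{\pm1\}$, let $\mathcal D_\chi$ be the set of negative discriminants with $\chi(\Delta)=-1$. We assume no continuity or periodicity of $\chi$.

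**Theorem 9.** *Let $\chi$ be nontrivial. Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $R\in K(j)$.*

*(a) If $R$ is nonconstant, then $\mathrm N_\Delta(R)$ fails to be an $S$-unit for infinitely many $\Delta\in\mathcal D_\chi$.*

*(b) If $R$ is not a polynomial, then $\mathrm{Tr}_\Delta(R)$ fails to be an $S$-integer for infinitely many $\Delta\in\mathcal D_\chi$.*

### 3.1. Setting up the proof

The fundamental discriminants in $\mathcal D_\chi$ have positive lower density. This is clear if $\chi$ is the sign character. Otherwise $\chi(q)=-1$ for some prime $q$. Then, for each squarefree $t>0$ prime to $q$, one of $\mathbb Q(\sqrt{-t})$ and $\mathbb Q(\sqrt{-qt})$ has its discriminant in $\mathcal D_\chi$.

Suppose the theorem is false. Let $x_1,\dots,x_r$ be the finite zeros and poles of $R$ in case (a), and its finite poles in case (b). In both cases $r\ge1$. Enlarge $K$ and $S$ so that the $x_i$ lie in $K$ and, outside $S$:

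* the $x_i$ are integral and pairwise incongruent;
* in case (a), $R=c\prod(j-x_i)^{m_i}$ with $c$ a unit;
* in case (b), the partial fraction expansion of $R$ has integral coefficients, with unit leading coefficient at each $x_i$.

Let $v$ be a place of $\overline{\mathbb Q}$ not above $S$. A *hit* for $(\Delta,v)$ is a pair $(i,y)$ with $y\in\mathcal C_\Delta$ and $\delta_v(x_i,y)>0$. We call $\delta_v(x_i,y)$ its *depth*.

For all but finitely many $\Delta\in\mathcal D_\chi$, every hit at every such $v$ satisfies
$$\delta_v(x_i,y)\le(\deg R)\sum_{(i',y')\ne(i,y)}\delta_v(x_{i'},y'),\tag{1}$$
where the sum is over the other hits for $(\Delta,v)$. In case (a), this holds because the valuations of the $R(y)$ sum to zero. In case (b), a nonintegral term of an integral sum must be matched by another term at least as large.

### 3.2. The case where every $x_i$ is a singular modulus

We construct pairs $(\Delta,v)$ with exactly one hit, contradicting (1).

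Let $x_i$ have discriminant $\Delta_i$, with $|\Delta_1|$ maximal. Choose a fundamental $\Delta_0\in\mathcal D_\chi$ whose field differs from all the $\mathbb Q(\sqrt{\Delta_i})$.

Hecke's equidistribution theorem [He], applied in $\mathbb Q(\sqrt{\Delta_0\Delta_1})$, gives infinitely many degree one prime elements $\xi\equiv1$ modulo any fixed conductor, with $\xi>0>\xi'$ and $|\xi/\xi'|$ as close to $1$ as we wish. Writing $\xi=(t+f\sqrt{\Delta_0\Delta_1})/2$, we obtain infinitely many primes
$$\ell=\frac{\Delta\Delta_1-t^2}{4},\qquad \Delta=f^2\Delta_0\in\mathcal D_\chi,\qquad |t|<f.$$
For large $\ell$ we have $\ell\nmid\Delta\Delta_1$, since otherwise $\ell$ divides both $f$ and $t$. Also
$$4\ell>|\Delta|(|\Delta_1|-1),\qquad \Delta\Delta_1<8\ell.\tag{2}$$

*Existence of a hit.* Take the definite quaternion algebra with generators satisfying $a^2=\Delta_1$, $b^2=\Delta$ and $ab+ba=2t$. Put $\alpha=(\Delta_1+a)/2$ and $\beta=(\Delta+b)/2$. Then $1,\alpha,\beta,\alpha\beta$ span an order of reduced discriminant $\ell$. It is therefore a maximal order in the algebra ramified at $\ell$ and $\infty$, and equals $\operatorname{End}\bar E$ for some supersingular curve $\bar E$.

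Lift $(\bar E,\mathbb Z[\alpha])$ and $(\bar E,\mathbb Z[\beta])$ by (S1). After conjugating the place $v$, the first lift is $x_1$. This gives a hit $(1,y)$.

*Uniqueness.* Let $(i,y')$ be any hit for $(\Delta,v)$. The common reduction $\bar E'$ has noncommuting endomorphisms $\alpha',\beta'$ of discriminants $\Delta_i,\Delta$. By Lemma 5, $(\Delta\Delta_i-t'^2)/4$ is a positive multiple of $\ell$. Then (2) forces $\Delta_i=\Delta_1$ and $t'=\pm t$.

So there is an isomorphism $\operatorname{End}\bar E\to\operatorname{End}\bar E'$ taking $\mathbb Z[\alpha]$ to $\mathbb Z[\alpha']$ and $\mathbb Z[\beta]$ to $\mathbb Z[\beta']$. By Skolem–Noether it is induced by an isogeny, whose kernel is stable under $\operatorname{End}\bar E$. That isogeny is therefore an isomorphism composed with $N\pi^k$, where $N\in\mathbb Z$ and $\pi=\alpha\beta-\beta\alpha$ has degree $\ell$.

Since $\pi$ anticommutes with $a$ and $b$, it normalizes both subrings. Thus some isomorphism $\bar E\cong\bar E'$ matches both pairs of subrings. Uniqueness in (S1) gives $x_i=x_1$ and $y'=y$.

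### 3.3. The case where some $x_i$ is not a singular modulus

Let $x_1,\dots,x_s$ be those $x_i$ lying in one non-CM isogeny class, numbered as in Lemma 8. Enlarge $K$ so that $Y$ is defined over it. Extend each place $v$ of $K$ to $\overline{\mathbb Q}$, and put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Implied constants below are independent of the large parameter $X$ and of $v$.

Let $\mathcal D(X)$ be the set of fundamental $\Delta\in\mathcal D_\chi$ with $\sqrt X\le|\Delta|\le X$. For each $v\in S$, remove from it the discriminants of the two points omitted in Lemma 6 for $x=x_1$. By positive density and (S5),
$$\sum_{\Delta\in\mathcal D(X)}h(\Delta)\gg X^{3/2}.$$

Put
$$\widetilde{\mathcal C}_\Delta=\{\mathbf y\in Y:y_1\in\mathcal C_\Delta,\ y_2,\dots,y_s\notin\mathcal C_\Delta\},\qquad \lambda_v(\mathbf y)=\min_{i\le s}\delta_v(x_i,y_i).$$
The set $\widetilde{\mathcal C}_\Delta$ is stable under $G_K$, and maps onto $\mathcal C_\Delta$ with bounded fibres. We will obtain incompatible bounds for
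$$\mathcal I=\sum_vn_v\mathcal I_v,\qquad \mathcal I_v=\sum_{\Delta\in\mathcal D(X)}\ \sum_{\mathbf y\in\widetilde{\mathcal C}_\Delta}\lambda_v(\mathbf y).$$

**Lower bound.** Put $z_i=y_i-x_i$. Averaged over a Galois orbit, $\sum_vn_v\lambda_v(\mathbf y)$ equals
$$\operatorname{ht}(1:z_1:\dots:z_s)-\operatorname{ht}(z_1:\dots:z_s).$$
On the smooth projective model of $Y$, this is a Weil height for the divisor of common zeros of the $z_i$. That divisor has positive degree, so the expression is at least $c\operatorname{ht}(y_1)-O(1)$ for some $c>0$. By (S3),
$$\mathcal I\gg X^{3/2}\log X.\tag{3}$$

**Two deep hits force an isogeny modulo $v$.** Let $\mathbf y\in\widetilde{\mathcal C}_\Delta$ and $y'\in\mathcal C_\Delta$. By Minkowski's bound and Lemma 8(1), each $y_i$ is joined to $y'$ by a cyclic isogeny of degree at most $c_1\sqrt X$, for a fixed $c_1$.

For $v\notin S$, let $\tau_v$ be the maximum of $-\log|\Phi_N(x_i,x_{i'})|_v$ over all $i,i'\le r$ and $N\le c_1\sqrt X$ for which the value $\Phi_N(x_i,x_{i'})$ is nonzero. By (S4),
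$$\sum_{v\notin S}n_v\tau_v\ll\sum_{N\le c_1\sqrt X}\psi(N)\log 2N\ll X\log X.\tag{4}$$

We claim that every hit $(i,y')\ne(1,y_1)$ satisfies
$$\min\{\lambda_v(\mathbf y),\delta_v(x_i,y')\}\le\tau_v.\tag{5}$$

* If $i>s$, choose $N\le c_1\sqrt X$ with $\Phi_N(y_1,y')=0$. We have $\Phi_N(x_1,x_i)\ne0$, since $x_1$ and $x_i$ are not isogenous.
* If $i\le s$, then $y_i\ne y'$, so $\Phi_N(y_i,y')=0$ for some $1<N\le c_1\sqrt X$. We have $\Phi_N(x_i,x_i)\ne0$, since $x_i$ is non-CM.

In each case the nonzero value is congruent to zero to at least the depth on the left of (5). This proves the claim.

It follows that
$$\sum_{\mathbf y\in\widetilde{\mathcal C}_\Delta}\lambda_v(\mathbf y)\ll\sum_{i\le r}\sum_{y\in\mathcal C_\Delta}\min\{\delta_v(x_i,y),\tau_v\}.\tag{6}$$
This is immediate for the terms with $\lambda_v(\mathbf y)\le\tau_v$. If $\lambda_v(\mathbf y)>\tau_v$, then by (5) all hits other than $(1,y_1)$ have depth at most $\tau_v$. So this happens for only one $y_1$, and (1) bounds its contribution.

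**Upper bound.** There are three kinds of places.

* If $v\in S$, then $\mathcal I_v\ll X^{3/2}$, by Lemma 6 and the definition of $\mathcal D(X)$.
* Suppose $v\notin S$ and $x_1$ is ordinary at $v$. Only discriminants with ordinary reduction at $v$ contribute. By (6) and Lemma 6, $\mathcal I_v\ll\tau_v$.
* Suppose $v\notin S$ lies above $\ell$ and $x_1$ is supersingular at $v$. If $\tau_v=0$, then $\mathcal I_v=0$ by (6). Otherwise (6) and Lemma 6 give $\mathcal I_v\ll\tau_v+(X\ell^{-1/2}+X^{3/2}\ell^{-1})\log\ell$.

Let $\mathcal L$ be the set of primes below places of the third kind with $\tau_v>0$. By (4), $\sum_{\ell\in\mathcal L}\log\ell\ll X\log X$. Splitting the sums at $\ell=X\log X$, and using Chebyshev's bound and Lemma 7, we get
$$\sum_{\ell\in\mathcal L}\frac{\log\ell}{\sqrt\ell}\ll\sqrt{X\log X},\qquad \sum_{\ell\in\mathcal L}\frac{\log\ell}{\ell}=o(\log X).$$
Hence $\mathcal I=o(X^{3/2}\log X)$, contradicting (3). This proves Theorem 9. ∎

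## 4. Passage to characteristic $p$

**Proposition 10.** *Given $n\ge1$ and $m\ne0$, there is a computable bound beyond which every prime $p$ with $\left(\frac mp\right)=-1$ has the following property.*

*Let $\Sigma\subset\overline{\mathbb F}_p$ have at most $n$ elements. Call a negative discriminant $\Delta$ admissible if $\left(\frac\Delta p\right)=-1$ and $H_\Delta$ has no root in $\Sigma$. A function $R\in\overline{\mathbb F}_p(j)$ of degree at most $n$ is constant if either of the following holds:*

*(a) its finite zeros and poles lie in $\Sigma$, and $\mathrm N_\Delta(R)^{h(\Delta')}=\mathrm N_{\Delta'}(R)^{h(\Delta)}$ for all admissible $\Delta,\Delta'$;*

*(b) its finite poles lie in $\Sigma$, and $h(\Delta')\mathrm{Tr}_\Delta(R)=h(\Delta)\mathrm{Tr}_{\Delta'}(R)$ for all admissible $\Delta,\Delta'$.*

*Proof.* For an algebraically closed field $k$ and a set $\mathcal D$ of discriminants, let $\mathsf P(k,\mathcal D)$ be the stated property with $k$ in place of $\overline{\mathbb F}_p$, and with "$\Delta\in\mathcal D$" in place of "$\left(\frac\Delta p\right)=-1$". For finite $\mathcal D$, it is a first-order sentence about $k$.

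We claim that there is an $L$ such that $\mathsf P(\mathbb C,\mathcal D_\chi\cap[-L,0))$ holds for every $\chi$ with $\chi(m)=-1$.

If not, take an ultraproduct of counterexamples as $L\to\infty$. This gives a character $\chi$ with $\chi(m)=-1$ and a counterexample $(\Sigma,R)$ to $\mathsf P(k,\mathcal D_\chi)$, with $k$ of characteristic zero. In characteristic zero, $\Sigma$ excludes only finitely many discriminants.

Write $R=P/Q$ in lowest terms. Specialize to $\overline{\mathbb Q}$ the ring generated by the coefficients of $P$ and $Q$ and by the inverses of their leading coefficients and their resultant. After clearing denominators, the identities in (a) or (b) are polynomial identities in those coefficients. So we obtain a nonconstant $R$ over a number field that satisfies them for all $\Delta,\Delta'\in\mathcal D_\chi$ outside a finite set.

Fix such a $\Delta'$. In case (a), all these $\mathrm N_\Delta(R)$ are $S$-units for a fixed $S$, contradicting Theorem 9(a).

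In case (b), $\mathrm{Tr}_\Delta(R)=c\,h(\Delta)$ for a constant $c$. By Theorem 9(b), $R$ is a polynomial. But one root of $H_\Delta$ has absolute value asymptotic to $e^{\pi\sqrt{|\Delta|}}$, and all the others are $O(e^{\pi\sqrt{|\Delta|}/2})$. So the trace of a nonconstant polynomial is not $O(h(\Delta))$. This proves the claim.

The claim involves only finitely many sentences, so they hold in all sufficiently large characteristics. Apply this to the Legendre symbol modulo $p$, extended to $\mathbb Q^\times$ by $\chi(p)=1$. Quantifier elimination lets us find $L$ by search, and then bound the exceptional characteristics. ∎

## 5. Proof of Theorem 1

### 5.1. The modular curve at $p$

Let $p$ be large. Put $W=W(\overline{\mathbb F}_p)$ and $J=J_0(p)$. We use the following known results.

**(M1)** [DR]. The curve $X_0(p)$ has a model $\mathcal X/W$ whose special fibre consists of two lines $C_\infty$ and $C_0$. The function $j$ is a coordinate on $C_\infty$, and the lines cross at the supersingular values. The involution $w$ exchanges the lines and sends the node $s$ to $s^p$. The completed local ring at a closed point is $W[[u]]$ or $W[[u,u']]/(uu'-p^e)$, with $e\le3$.

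**(M2)** ([Ma1, Appendix], [Ri, §§2–3].) The identity component of the Néron model of $J$ is $\operatorname{Pic}^0_{\mathcal X/W}$. Its special fibre is a torus. The character group is, Hecke-equivariantly, the group $\mathcal M$ of degree zero divisors $\gamma=\sum\gamma_s[s]$ on the supersingular points. The component group is generated by $(\infty)-(0)$, and its order is the numerator of $(p-1)/12$.

**(M3)** (Mumford, Manin–Drinfeld; see [GvdP].) There is a Schottky uniformization $\Omega\to X_0(p)_{\mathbb C_p}$, and $J(\mathbb C_p)$ is the quotient of $\operatorname{Hom}(\mathcal M,\mathbb C_p^\times)$ by a lattice. There are invertible analytic functions $\theta_\gamma$ on $\Omega$ such that the class of a degree zero divisor $Z$ is represented by $\gamma\mapsto\theta_\gamma(\widetilde Z)$, for any lift $\widetilde Z$.

The form $\omega_\gamma=d\theta_\gamma/\theta_\gamma$ is a section of the relative dualizing sheaf of $\mathcal X$, with residue $\gamma_s$ on the suitably oriented annulus at $s$. Its reduction has residue $\gamma_s$ at $s$ on $C_\infty$, and residue $-\gamma_s$ on $C_0$.

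**(M4)** The winding quotient $J_e$ is the optimal quotient of $J$ attached to the newforms $f$ with $L(f,1)\neq0$. The group $J_e(\mathbb Q)$ is finite [KL].

At prime level, the component group of $J$ surjects onto that of any optimal quotient [Em]. Equivalently, the character group of the quotient is saturated in $\mathcal M$. So the character group $\mathcal M_e$ of $J_e$ consists of all $\gamma\in\mathcal M$ whose $f$-component vanishes whenever $L(f,1)=0$.

**(M5)** (Gross's formula; [Gr2], [Zh], and [Pa1, §4].) If $\left(\frac\Delta p\right)=-1$, the divisor $e_\Delta$ of roots of $H_\Delta$ modulo $p$ is supported on supersingular points. For fundamental $\Delta$, the squared length of its $f$-component is a nonzero multiple of $L(f,1)L(f\otimes\chi_\Delta,1)$. For other $\Delta$, the divisor $e_\Delta$ is a rational combination of Hecke translates of the fundamental one.

By (M4) and (M5), if $\left(\frac\Delta p\right)=\left(\frac{\Delta'}p\right)=-1$, then
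$$\gamma=h(\Delta')e_\Delta-h(\Delta)e_{\Delta'}\in\mathcal M_e,\qquad \gamma_{s^p}=\gamma_s.\tag{7}$$

### 5.2. A divisor of bounded degree

Let $D$ be the sum of the Galois conjugates of $x$. Put
$$Z^+=6(T_3D+4wD),\qquad Z^-=wZ^+,\qquad Z=Z^+-Z^-=6(T_3-4)(D-wD).$$
Then $wZ=-Z$ and $\deg Z^\pm\le n:=48d$. We will prove that $Z=0$. Assume that $p>12n+1$, and that Proposition 10 holds at $p$ with the parameter $4n^2$.

The finite group $J_e(\mathbb Q)$ injects into $J_e(\mathbb F_3)$, where $T_3=4$ by the Eichler–Shimura relation. Hence $Z$ maps to zero in $J_e$. Since $T_3-4$ kills $(\infty)-(0)$, the divisor $Z$ also maps to zero in the component group of $J$.

The local class groups of $\mathcal X$ are killed by $6$, so the closures $\mathcal Z^\pm$ of $Z^\pm$ are Cartier. The divisor $\mathcal Z=\mathcal Z^+-\mathcal Z^-$ has degrees $a$ and $-a$ on $C_\infty$ and $C_0$, with $|a|\le n$. By (M2), $Z-a((\infty)-(0))$ lies in the identity component. So the order of the component group divides $a$, and $a=0$.

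Let $\Sigma$ be the set of finite $j$-coordinates of the points where $\mathcal Z^+\cup\mathcal Z^-$ meets $C_\infty$. It has at most $2n$ elements. From now on, $\gamma$ denotes any divisor (7) formed from admissible $\Delta,\Delta'$. Its support is disjoint from $\mathcal Z^\pm$.

### 5.3. The restriction of $\mathcal Z$ to each component is zero

Choose $R\in\overline{\mathbb F}_p(j)$ with divisor $\mathcal Z|_{C_\infty}$. It has degree at most $n$. Since $w\mathcal Z=-\mathcal Z$, the bundle $\mathcal O(\mathcal Z)$ is trivialized on $C_\infty$ by $R^{-1}$, and on $C_0$ by $R\circ w$. At a node $s\notin\Sigma$, these trivializations differ by the factor $R(s)R(s^p)$.

The class of this bundle in the torus is killed by $\mathcal M_e$, because $Z$ vanishes in $J_e$. Therefore
$$1=\prod_s\bigl(R(s)R(s^p)\bigr)^{\gamma_s}=\prod_sR(s)^{2\gamma_s}.$$
By Proposition 10(a), $R^2$ is constant. So $\mathcal Z$ restricts to the zero divisor on $C_\infty$, and by symmetry on $C_0$.

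### 5.4. The divisor $Z$ is zero

For a closed point $z$ of $\mathcal Z^+\cup\mathcal Z^-$, let $U_z$ be its residue disc or annulus. Let $Z_z=\sum n_P(P)$ be the part of $Z$ in $U_z$.

**An exact $p$-adic identity.** The degree of $Z_z$ is the sum of the orders of $\mathcal Z$ on the branches through $z$. By §5.3, it is zero. At a node, the valuation of $\prod u(P)^{n_P}$ is $e$ times the order of $\mathcal Z$ on the branch $u=0$, so it too is zero.

An invertible function has constant absolute value on a disc, and absolute value $c|u|^k$ on an annulus. Hence $|\prod g(P)^{n_P}|=1$ for every invertible analytic function $g$ on $U_z$.

Lift each $U_z$ isomorphically to $\Omega$, and let $\widetilde Z$ be the resulting lift of $Z$. The homomorphism representing $Z$ in (M3) then has unit values. Its restriction to $\mathcal M_e$ is a period of $J_e$, and a period with unit values is trivial. Thus
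$$\theta_\gamma(\widetilde Z)=1.\tag{8}$$

For each branch $\mathfrak b$ of the special fibre through $z$, let $u_{\mathfrak b}$ be its coordinate from (M1). The form $\omega_\gamma$ has no residue on $U_z$, so there
$$\log\theta_\gamma=\text{constant}+\sum_{\mathfrak b\ni z}\sum_{k\ge1}\frac{a_{\mathfrak b,k}}k\,u_{\mathfrak b}^k,$$
with integral $a_{\mathfrak b,k}$. Define the moments
$$M_{\mathfrak b,k}=\sum_Pn_Pu_{\mathfrak b}(P)^k\in W.$$
They do not depend on $\gamma$. The logarithm of (8) reads
$$\sum_{\mathfrak b}\sum_{k\ge1}\frac{a_{\mathfrak b,k}M_{\mathfrak b,k}}k=0.\tag{9}$$

**Only boundedly many moments matter.** Suppose $Z\ne0$. Since $u_{\mathfrak b}$ is injective on $U_z$, some moment is nonzero. Let $\nu$ be the least valuation of a moment.

The characteristic polynomial of $u_{\mathfrak b}$ on the part of $\mathcal Z^++\mathcal Z^-$ at $z$ has degree at most $2n$, and its lower coefficients are divisible by $p$. The resulting recurrence gives
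$$v_p(M_{\mathfrak b,k})\ge\nu+\left\lfloor\frac{k-1}{2n}\right\rfloor.$$
Since $p>4n$, this implies $v_p(M_{\mathfrak b,k}/k)>\nu$ for all $k>2n$.

On each branch, define the principal part
$$P_{\mathfrak b}=\sum_{k=1}^{2n}\frac{p^{-\nu}M_{\mathfrak b,k}}k\,u_{\mathfrak b}^{-k}\pmod p.$$
These are not all zero. Dividing (9) by $p^\nu$ and reducing gives
$$\sum_{\mathfrak b}\operatorname{Res}_{\mathfrak b}(P_{\mathfrak b}\,\bar\omega_\gamma)=0.\tag{10}$$

**A rational function with trivial traces.** Among principal parts of order at most $2n<p$, the $P_{\mathfrak b}$ are characterized by
$$p^{-\nu}\sum_Pn_Pg(P)\equiv\sum_{\mathfrak b\ni z}\operatorname{Res}_{\mathfrak b}(P_{\mathfrak b}\,dg)\pmod p\qquad(g\in\widehat{\mathcal O}_{\mathcal X,z}).$$
So they are independent of the coordinates. Since $wZ=-Z$, the collection is anti-invariant under $w$.

Let $R\in\overline{\mathbb F}_p(j)$ have the principal parts $P_{\mathfrak b}$ on $C_\infty$ and no other poles. Then $-R\circ w$ has the prescribed principal parts on $C_0$. The function $R$ is nonconstant, has degree at most $4n^2$, and has its finite poles in $\Sigma$.

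Apply the residue theorem on each component. Equation (10) becomes
$$0=-\sum_s\gamma_sR(s)-\sum_s\gamma_sR(s^p)=-2\sum_s\gamma_sR(s).$$
This holds for all admissible $\Delta,\Delta'$, contradicting Proposition 10(b). Hence $Z=0$.

### 5.5. Conclusion

We have shown that $T_3D+4wD=T_3wD+4D$. If $D\ne wD$, these two Galois orbits are disjoint. Then $T_3D\ge4D$, and comparing degrees gives $T_3D=4D$. So the finite set $j(D)$ is closed under $3$-isogenies. This is impossible, because $j(3^k\tau)\to\infty$.

Thus $wD=D$, which says that $w(x)$ is a conjugate of $x$.

If $w(x)=x$, then $j(x)$ has discriminant $-p$ or $-4p$. The class number of $\mathbb Q(\sqrt{-p})$ is then at most $d$. This bounds $p$ effectively, by Goldfeld–Gross–Zagier (see [Oe]). Theorem 1 is proved. ∎

## 6. Proofs of the corollaries

*Corollary 2.* By Theorem 1, $w$ induces an automorphism of order $2$ of the field $\mathbb Q(x)$. So $\mathbb Q(x)$ is not contained in a field of odd degree. Taking $m=-1,2,3$ gives the first assertion. Taking for $m$ each of the first $k$ primes shows that the exceptional primes have upper density at most $2^{-k}$, for every $k$. ∎

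*Corollary 3.* In either situation we obtain a non-CM curve $E$ with two independent $p$-isogenies over a field of degree at most $2d$. For a cyclic $p^2$-isogeny, take $E$ to be the middle curve. By Theorem 1, the $j$-invariants of both targets are conjugates of $j(E)$.

So the conjugates of $j(E)$ span a finite subgraph of the $p$-isogeny graph in which every vertex has degree at least $2$. Such a graph contains a closed path without backtracking. That path gives a cyclic endomorphism of degree greater than $1$, which is impossible without CM. ∎

*Corollary 4.* By [LV, Theorem 1], outside a finite set of primes depending on $K$, a $K$-rational $p$-isogeny forces either that $K$ contains an imaginary quadratic field or that $p\equiv3\pmod4$. The hypothesis on $K$ excludes the first alternative. In the second, Theorem 1 with $m=-1$ shows that for large $p$ some subfield of $K$ has an automorphism of order $2$. This is also excluded. ∎
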